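\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ext}{\textstyle\bigwedge\nolimits}
\DeclareMathOperator{\Sym}{Sym}
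\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ord}{ord}

\title{Murmurations of elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
He, Lee, Oliver and Pozdnyakov observed that the Frobenius traces of elliptic curves, at primes comparable to the conductor, correlate with the parity of the rank. We prove asymptotic formulas with power-saving errors for the correlation between these traces and the root number over $\F_q(t)$, for every sufficiently large fixed $q$ prime to $6$. The curves may be ordered by conductor or by height. In the second case we obtain the function-field form of a conjecture of Sawin and Sutherland. The main ingredient is a vanishing theorem for the twisted cohomology of spaces of Weierstrass equations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
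\tableofcontents

\section{Introduction}

In 2022, He, Lee, Oliver and Pozdnyakov~\cite{HLOP} averaged the Frobenius traces $a_p(E)$ over elliptic curves $E/\Q$ of given rank and nearly equal conductor. For $p$ comparable to the conductor, the averages follow a regular pattern, which they called a \emph{murmuration}. The pattern changes sign with the parity of the rank, and it is now usually measured by the mean of $\epsilon(E)a_p(E)$, where $\epsilon(E)$ is the root number. The problem is to show that this mean has a limit, the \emph{murmuration density}, and to compute it.

Such densities are known for several families of modular forms and Dirichlet characters, in some cases under GRH \cite{Zubrilina,BBLL,LOP}. Much less is known for elliptic curves. Cowan~\cite{Cowan} obtained a formula assuming the Ratios Conjecture and further hypotheses. Sawin and Sutherland~\cite[Conjecture~1]{SSu} conjectured an explicit density for curves ordered by height. They proved a smoothed variant in which the primes are replaced by the integers with no prime factor below a fixed bound. Recently, Kumar~\cite{Kumar} treated sums over all integers in short intervals. For the sum over primes the conjecture is open, as is the problem for the original ordering by conductor.

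Over function fields, Lal\'in--Lee--Oliver--Pozdnyakov~\cite{LLOP} computed the densities for quadratic and cubic characters, and related the former to the homological stability theorems of \cite{BDPW,MPPRW}. Wachs~\cite{Wachs} studied a family of elliptic curves of bounded conductor. In this paper we determine the murmuration density over primes for the full family of elliptic curves over $\F_q(t)$, in both orderings, when $q$ is large and fixed.

\subsection{Local factors}
Let $K=\F_q(t)$ have characteristic $p\ge5$. For a place $P$ of $K$, possibly infinite, let $\cO_P$ be the completed local ring and put $|P|=q^{\deg P}$. For $(A,B)\in\cO_P^2$, put $\Delta=4A^3+27B^2$ and
\[
 a_P=|P|-\#\{(x,y)\in(\cO_P/P)^2:y^2=x^3+Ax+B\}.
\]
Let $\chi_P=1$ if $\Delta$ is a unit and $\chi_P=0$ otherwise, and define
\begin{equation}\label{eq:LP}
 \cL_P(u)=\bigl(1-a_P|P|^{-1}u^{\deg P}+\chi_P|P|^{-1}u^{2\deg P}\bigr)^{-1}.
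\end{equation}
The pair $(A,B)$ is \emph{minimal} if $\Delta\ne0$ and either $\ord_PA<4$ or $\ord_PB<6$. Its \emph{defect} $\delta_P\ge0$ is then $\ord_P\Delta$ minus the conductor exponent. Write $\int_{\min}$ for integration over minimal pairs against the Haar probability measure of $\cO_P^2$. Put
\begin{align}
 \cD(z)&=\prod_P\int_{\min}z^{\delta_P\deg P},\label{eq:D}\\
 \cG(w,z)&=\Bigl(1-\frac1q\Bigr)\prod_P\Bigl(1-\frac1{|P|}\Bigr)^{-1}
   \int_{\min}\frac{\cL_P(1/w)}{\cL_P(w)}\,z^{\delta_P\deg P}
   =\sum_{j\in\Z}\cG_j(z)w^{j+4}.\label{eq:G}
\end{align}
The products converge absolutely for $|z|<q^{11/12}$ and $q^{-1/5}<|w|<1$, by Lemma~\ref{lem:euler}. Table~\ref{tab:types} expresses each local integral as an explicit rational function.

\subsection{Two unconditional results over $\F_q(t)$}
For an elliptic curve $E/K$, let $n(E)$ be the degree of its conductor. Its \emph{height} is the integer $h$ for which the minimal discriminant has degree $12h$. Both degrees include the infinite place. For $D\ge1$, let $\overline a_D(E)$ be the mean of $a_P(E)$ over the places of degree $D$, and put $\overline a_D(E)=0$ for $D\le0$. Taking $D=n(E)+j$ fixes the ratio of $|P|$ to the norm of the conductor to be $q^j$.

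Let $\mathcal E(n)$ be the set of isomorphism classes of $E/K$ with $n(E)=n$ whose $j$-invariant is not in $K^p$. Every non-isotrivial curve is an iterated Frobenius twist of exactly one curve with $j$-invariant outside $K^p$. These twists all have the same conductor and $L$-function, so only one of them should be counted.

There are absolute constants $q_0$ and $c>0$ for which the following two theorems hold.

\begin{theorem}[Conductor ordering]\label{thm:conductor}
Fix a prime power $q>q_0$ prime to $6$. As $n\to\infty$, uniformly for $|j|\le n/400$, we have
\[
 \frac1{\#\mathcal E(n)}\sum_{E\in\mathcal E(n)}\epsilon(E)\,\overline a_{n+j}(E)
 =\frac{\sum_{\xi^{12}=1}\xi^n\,\cG_j(\xi q^{5/6})}
       {\sum_{\xi^{12}=1}\xi^n\,\cD(\xi q^{5/6})}+O_q(q^{-cn}).
\]
The main term depends only on $q$, $j$ and $n\bmod12$, and its denominator is positive.
\end{theorem}

\begin{theorem}[Height ordering]\label{thm:height}
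Fix a prime power $q>q_0$ prime to $6$. Let $\mathcal E^{\rm ht}(h)$ be the set of isomorphism classes of all elliptic curves over $K$ of height $h$. As $h\to\infty$, uniformly for $|j|\le h/30$, we have
\[
 \frac1{\#\mathcal E^{\rm ht}(h)}\sum_{E\in\mathcal E^{\rm ht}(h)}
 \epsilon(E)\,\overline a_{n(E)+j}(E)=\frac{\cG_j(1)}{\cD(1)}+O_q(q^{-ch}).
\]
\end{theorem}

Both densities vanish for odd $j$. For even $j$ they equal $\ind_{j\ge0}+O_q(q^{-|j|/5})$, by Lemma~\ref{lem:euler}. The limiting values $0$ and $1$ are those predicted by random orthogonal matrices, and the Euler product~\eqref{eq:G} describes the passage between them.

\subsection{Overview of the paper}
Let $c_k$ and $m_l$ be the coefficients of the normalized $L$-function of $E$ and of its reciprocal. In Section~\ref{sec:ratios} we use the functional equation to reduce both theorems to the average of
\[
 \sum_{k\le n(E)-4}k\,c_k\,m_{k+j+4}.
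\]
The functional equation absorbs the root number in the same way in \cite{Cowan,SSu}. For $k<h/20$, we evaluate the average of $c_km_l$ by a sieve in Section~\ref{sec:main}, and this gives the main term. But $k$ runs up to about $12h$, far beyond the range where the Weierstrass coefficients are equidistributed in residue classes.

For $k\ge h/20$ we argue geometrically. Up to sign, $c_km_l$ is the trace function of $\ext^k\cH\otimes\Sym^l\cH$ for a sheaf $\cH$ on the space of Weierstrass equations. Sections~\ref{sec:local} and~\ref{sec:vanishing} show that its compactly supported cohomology vanishes in the top $\kappa h$ degrees, for an absolute $\kappa>0$. Section~\ref{sec:sums} turns this into a saving of $q^{-\kappa h/2}$ at a cost of $C^h$, with $C$ absolute. This is the reason that $q$ must be large. We work throughout with both the height and the conductor degree prescribed, so the two orderings follow from a single estimate.

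\subsection{Proof sketch of the vanishing theorem}
Vanishing theorems for exterior powers are known on configuration spaces and Hurwitz spaces \cite{BDPW,MPPRW,ES}, where the proofs use braid groups. We use the singularities of Weierstrass surfaces instead.

By a Lefschetz argument, it suffices to prove a local vanishing statement at most points of one linear subspace, of dimension proportional to $h$. We take the equations that are highly non-minimal at each of $\nu\asymp h$ fixed points of $\PP^1$. The corresponding surfaces have $\nu$ singular points whose vanishing cycles account for nearly all of $\cH$. These singular points deform independently, so the K\"unneth formula applies. A large exterior power must involve several vanishing cycles at many of the $\nu$ points. At each such point the local monodromy has no invariants, and we gain one cohomological degree.

\subsection{Further remarks}
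The density in Theorem~\ref{thm:height} has the same local factors as that of Sawin and Sutherland. With $w_P=w^{\deg P}$, we have for every reduction type
\[
 \cL_P(1/w)/\cL_P(w)=w_P^2+(1-\chi_P|P|^{-1})(1-w_P^2)\cL_P(1/w).
\]
In the notation of \cite[Definitions~5 and~6]{SSu}, the local factor of $\cG(w,1)/\cD(1)$ is therefore
\[
 \sum_{i\ge0}\frac{\ell_{P,2i}}{(|P|w_P)^{2i}}
 +w_P^2\Bigl(\frac{\hat\ell_{P,0}}{|P|-1}-\sum_{i\ge1}\frac{\hat\ell_{P,2i}}{(|P|w_P)^{2i}}\Bigr).
\]
For a rational prime $P>3$ and $w_P^2=P^{2s-1}$, this is the Euler factor of the Dirichlet series obtained by taking the Mellin transform of their density term by term.

We have not optimized $q_0$ or $c$. Our results concern the mean weighted by the root number and taken over all places of one degree. The method gives nothing over $\Q$ or for small $q$.

\subsection*{Notation}
We write $\kk=\overline{\F}_q$ and fix a prime $\ell\ne p$. Sheaves are constructible $\Q_\ell$-sheaves, and cohomology is taken over $\kk$. The letter $C$ denotes an absolute constant that may change from line to line. Implied constants may depend on $q$, except in Section~\ref{sec:sums} and in the local estimates of Lemma~\ref{lem:euler}. For standard facts on elliptic curves over $K$, see \cite{Ulmer}.

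\section{Ratios of $L$-functions and local densities}\label{sec:ratios}

\subsection{Weierstrass equations}
For $h\ge1$, let
\[
 V_h=H^0(\PP^1,\cO(4h)\oplus\cO(6h)),\qquad M=\dim V_h=10h+2.
\]
Its points are pairs $v=(A,B)$ of polynomials with $\deg A\le4h$ and $\deg B\le6h$. At infinity we use the pair $(t^{-4h}A,t^{-6h}B)$. Put
\[
 \Omega=2AB'-3A'B,\qquad V_h^\circ=\{v\in V_h:\Omega\ne0\}.
\]
The identity $A\Delta'-3A'\Delta=27B\Omega$ shows that $\Omega\ne0$ if and only if $\Delta\ne0$ and the $j$-invariant has nonzero derivative. For fixed $A\ne0$, the solutions $B$ of $\Omega=0$ form a vector space. The ratio of two nonzero solutions has derivative zero, so their degrees are congruent modulo $p$. The space thus has dimension at most $6h/5+1$. Including the case $A=0$, we get
\begin{equation}\label{eq:insep}
 \dim(V_h\setminus V_h^\circ)\le6h+2,\qquad
 \#(V_h\setminus V_h^\circ)(\F_q)\le2q^{6h+2}.
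\end{equation}

Let $X_{h,d}\subset V_h^\circ$ be the set of pairs that are minimal everywhere and have conductor degree $12h-d$. Equivalently, the sum of their defects over all geometric points of $\PP^1$ is $d$. We shall see in Section~\ref{sec:local} that $X_{h,d}$ is locally closed. Each class in $\mathcal E(12h-d)$ of height $h$ arises from exactly $(q-1)/2$ points of $X_{h,d}(\F_q)$, because its automorphism group is $\{\pm1\}$.

Put $\rho=|P|^{-1}$. The pairs in $\cO_P^2$ with good reduction have measure $1-\rho$, and the non-minimal pairs have measure $\rho^{10}$. Tate's algorithm gives the remaining cases, listed in Table~\ref{tab:types}. For type $\mathrm I_m$, the values $a_P=\pm1$ are equally likely. For the other types in the table, $a_P=0$.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llllll@{}}
\toprule
Type&$\ord A$&$\ord B$&$\ord\Delta$&Defect&Measure\\
\midrule
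$\mathrm I_m$ $(m\ge1)$&$0$&$0$&$m$&$m-1$&$\rho^m(1-\rho)^2$\\
II&$\ge1$&$1$&$2$&$0$&$\rho^2(1-\rho)$\\
III&$1$&$\ge2$&$3$&$1$&$\rho^3(1-\rho)$\\
IV&$\ge2$&$2$&$4$&$2$&$\rho^4(1-\rho)$\\
$\mathrm I_0^*$&$\ge2$&$\ge3$&$6$&$4$&$\rho^5(1-\rho)$\\
$\mathrm I_m^*$ $(m\ge1)$&$2$&$3$&$m+6$&$m+4$&$\rho^{m+5}(1-\rho)^2$\\
$\mathrm{IV}^*$&$\ge3$&$4$&$8$&$6$&$\rho^7(1-\rho)$\\
$\mathrm{III}^*$&$3$&$\ge5$&$9$&$7$&$\rho^8(1-\rho)$\\
$\mathrm{II}^*$&$\ge4$&$5$&$10$&$8$&$\rho^9(1-\rho)$\\
\bottomrule
\end{tabular}
\caption{Minimal pairs with bad reduction.}\label{tab:types}
\end{table}

The condition ``minimal with defect $\delta$'' depends only on $(A,B)\bmod P^{\delta+6}$. For $\delta\ge1$ it has measure at most $3\rho^{\delta+1}$. Since this holds over every finite residue field, the condition has codimension at least $\delta+1$ in the space of jets. Put
\begin{equation}\label{eq:theta}
 \theta_P=\ind_{\rm minimal}\,z^{\delta_P\deg P}-1.
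\end{equation}
The table shows that $\theta_P$ vanishes outside a set of measure $\rho^2$.

\subsection{The Euler product for the ratio}
For small $u,w,z$, define
\[
 R(u,w,z)=\prod_PR_P=\sum_{k,l,d\ge0}R_{k,l,d}\,u^kw^lz^d,\qquad
 R_P=\int_{\cO_P^2}\frac{\cL_P(u)}{\cL_P(w)}(1+\theta_P).
\]
We put $R_{k,l,d}=0$ for $l<0$. Note that $R(0,0,z)=\cD(z)$.

\begin{lemma}\label{lem:euler}
The products~\eqref{eq:D} and~\eqref{eq:G} converge absolutely for $|z|<q^{11/12}$ and $q^{-1/5}<|w|<1$. We have
\begin{equation}\label{eq:coeff}
 R_{k,l,d}\ll q^{-k/5-11d/12},\qquad
 [z^d]\,\cG_j(z)=-\sum_{k\ge0}kR_{k,k+j+4,d}.
\end{equation}
Moreover $\cG_j=0$ for odd $j$, and $\cG_j(z)=\ind_{j\ge0}\cD(z)+O(q^{-|j|/5})$ for even $j$.
\end{lemma}

\begin{proof}
Work in the polydisk $|u|,|w|<q^{1/5}$, $|z|<q^{11/12}$. Write $u_P=u^{\deg P}$ and $w_P=w^{\deg P}$, and expand $\cL_P(u)/\cL_P(w)$ in these variables. By the Hasse bound, the terms of total degree $i$ are $O((i+1)\rho^{3i/10})$. Those of odd degree integrate to zero, since twisting by a nonsquare unit changes the sign of $a_P$. The terms of degree two are
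\[
 \chi_P\rho\,(w_P^2-u_P^2)+a_P^2\rho^2(u_P^2-u_Pw_P).
\]
We have $\int\chi_P=1-\rho$. Also $\int a_P^2=|P|-1$, because $-a_P$ is the sum over $x$ of the quadratic character of $x^3+Ax+B$, and these values are pairwise independent and uniform modulo $P$. Finally,
\[
 \int|\theta_P|\le\rho^2+3\sum_{\delta\ge1}\rho^{1+\delta/12}\ll\rho^{13/12}.
\]
Hence $R_P=1+\rho(w_P^2-u_Pw_P)+O(\rho^{13/12})$, and
\[
 H(u,w,z)=\prod_PR_P\,\frac{1-\rho w_P^2}{1-\rho u_Pw_P}
\]
converges absolutely to a bounded holomorphic function on the polydisk. The zeta function of $\PP^1$ gives $\prod_P(1-\rho y^{\deg P})=(1-y)(1-y/q)$ for $|y|<1$. Therefore
\begin{equation}\label{eq:continuation}
 R(u,w,z)=\frac{(1-uw)(1-uw/q)}{(1-w^2)(1-w^2/q)}H(u,w,z),\qquad
 \cG(w,z)=\frac{(1-1/q)H(1/w,w,z)}{(1-w^2)(1-w^2/q)},
\end{equation}
and the convergence assertions follow.

Cauchy's estimate bounds the coefficients of $(1-w^2)R$ by $O(q^{-k/5-l/5-11d/12})$. Summing over $l$ gives the bound in~\eqref{eq:coeff}. By~\eqref{eq:continuation}, $\cG(w,z)$ is the value of $-u\,\partial_uR$ at $u=1/w$, which gives the identity in~\eqref{eq:coeff}.

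The function $H(1/w,w,z)$ is even in $w$ and equals $\cD(z)$ at $w=1$. Thus $\cG(w,z)-\cD(z)/(1-w^2)$ is even, holomorphic and bounded on $q^{-1/5}<|w|<q^{1/5}$. This proves the last assertion.
\end{proof}

\subsection{Absorbing the root number}
Let $E/K$ have positive height, and put $n=n(E)$ and $N=n-4$. Using a minimal equation at each place, define
\[
 \cL(u)=\prod_P\cL_P(u)=\sum_kc_ku^k,\qquad \frac1{\cL(u)}=\sum_lm_lu^l,
\]
with $m_l=0$ for $l<0$. By the theorems of Grothendieck and Deligne, $\cL(u)=\det(1-u\Theta)$ for a unitary $N\times N$ matrix $\Theta$, and $\cL(u)=\epsilon(E)u^N\cL(1/u)$. In particular $c_N=\epsilon(E)$.

\begin{lemma}\label{lem:explicit}
We have $\overline a_D(E)\ll n$ for all $D$. If $E$ is not isotrivial and $D=n+j\ge1$, then
\begin{equation}\label{eq:explicit}
 \epsilon(E)\,\overline a_D(E)=-\sum_{k=0}^Nk\,c_k\,m_{k+j+4}+\ind_{2\mid D}\,c_N+O(nq^{-D/6}).
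\end{equation}
\end{lemma}

\begin{proof}
Taking logarithms in the Euler product shows that $-q^D\tr\Theta^D$ is the sum, over $\PP^1(\F_{q^D})$, of the Frobenius traces of the fibers over $\F_{q^D}$. The points of degree $D$ contribute $q^D(1+O(q^{-D/2}))\overline a_D(E)$. The others contribute $O(q^D)$ by the Hasse bound. This proves the first assertion.

Points of degree at most $D/3$ contribute $O(q^{5D/6})$. Suppose $D$ is even. A good fiber over $\F_{q^{D/2}}$ with Frobenius $\phi$ contributes $\tr\phi^2=\tr\Sym^2\phi-q^{D/2}$. If $E$ is not isotrivial, the symmetric square of its Tate module is geometrically irreducible. It is tame, and is ramified at no more than $n$ points. By Deligne's bound~\cite{Deligne}, the points of $\PP^1(\F_{q^{D/2}})$ then contribute $-q^D+O(nq^{3D/4})$. Hence
\[
 \overline a_D(E)=-\tr\Theta^D+\ind_{2\mid D}+O(nq^{-D/6}).
\]
On the other hand, differentiating the functional equation gives
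\[
 \sum_{D\ge1}\tr\Theta^D\,u^D=-\frac{u\cL'(u)}{\cL(u)}
 =-N+\epsilon(E)u^N\sum_kk\,c_ku^{-k}\sum_lm_lu^l.
\]
Comparing coefficients of $u^D$ proves~\eqref{eq:explicit}.
\end{proof}

\section{Local deformations of Weierstrass surfaces}\label{sec:local}

In this section and the next we work over $\kk$.

\subsection{Independence of local conditions}
For $v=(A,B)\in V_h^\circ$, let $\cN\subset\cO(4h)\oplus\cO(6h)$ be the subsheaf generated locally by $(2A,3B)$ and $(A',B')$. It is well defined. Indeed, up to multiplication by units, a change of coordinate or of trivialization of $\cO(h)$ alters the second generator only by a multiple of the first. The following lemma expresses the absence of local-to-global obstructions, in the sense of Burns and Wahl~\cite{BW}.

\begin{lemma}\label{lem:surj}
The sheaf $\mathcal Q=(\cO(4h)\oplus\cO(6h))/\cN$ has finite support, and $V_h\to\bigoplus_{t_0\in\PP^1}\mathcal Q_{t_0}$ is surjective.
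\end{lemma}

\begin{proof}
The two generators have determinant $\Omega\ne0$. So $\mathcal Q$ has finite support, and $\cN$ is an extension of the tangent sheaf $\cO(2)$ by $\cO$. Hence $H^1(\PP^1,\cN)=0$.
\end{proof}

\begin{lemma}\label{lem:dim}
We have $\dim X_{h,d}\le M-d$.
\end{lemma}

\begin{proof}
After a change of coordinate on $\PP^1$, it suffices to consider pairs with defect zero at infinity. Fix positive integers $\delta_1,\dots,\delta_m$ with sum $d$. Let $J=(\kk[t]/t^{d+6})^2$, and let $J_i\subset J$ be the set of jets of minimal pairs with defect $\delta_i$. It has codimension at least $\delta_i+1$. It is stable under the smooth connected group of substitutions
\[
 (A,B)\longmapsto\bigl(c(t)^4A(g(t)),\,c(t)^6B(g(t))\bigr),\qquad c(0)g'(0)\ne0,\quad g(0)=0.
\]
Partition $J_i$ into finitely many smooth subvarieties stable under this group. The tangent space of such a subvariety at the jet of $(A,B)$ contains all multiples of $(2A,3B)$ and of $t(A',B')$.

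Consider the map $(v,t_1,\dots,t_m)\mapsto(v(t_i+t))_i\in J^m$, for $v\in V_h^\circ$ and distinct $t_i\in\A^1$. Varying $t_i$ supplies the tangent vector $(A',B')$ in the $i$th factor. Together with the vectors above, it spans the image of $\cN_{t_i}$ in $J$. By Lemma~\ref{lem:surj}, the map is therefore transverse to every product of our subvarieties. So the preimage of $\prod_iJ_i$ has dimension at most $M+m-\sum_i(\delta_i+1)=M-d$.
\end{proof}

\subsection{Vanishing cycles}
Let $f:\mathcal S\to V_h^\circ\times\PP^1$ be the family of Weierstrass cubics, and let $S_v\to\PP^1$ be the surface attached to $v$. It has finitely many singular points, with at most one in each fiber. The fibers of $f$ are integral, so $f_*\Q_\ell$ and $R^2f_*\Q_\ell$ are constant of rank one. Put
\[
 \cV=R^1f_*\Q_\ell,\qquad \cH=R^1\mathrm{pr}_{1*}\cV.
\]
The sheaf $\cV_v$ on $\PP^1$ is tame, has no punctual sections, and has irreducible generic stalk. Hence its cohomology is concentrated in degree one. By the Leray spectral sequence, $H^3(S_v)=0$, and $H^2(S_v)$ has a filtration with graded pieces $\Q_\ell(-1)$, $\cH_v$ and $\Q_\ell(-1)$. The Euler characteristic formula gives
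\begin{equation}\label{eq:rank}
 \dim\cH_v=\#\{\text{nodal fibers}\}+2\,\#\{\text{cuspidal fibers}\}-4\le12h-4.
\end{equation}
For minimal $v$ this is the conductor degree minus four. For $v\in X_{h,d}(\F_q)$, Frobenius acts on $\cH_v(1)$ with the same eigenvalues as $\Theta$.

Below we use sheaves on henselizations of varieties. These come from projective systems of flat constructible $\Z/\ell^m$-sheaves, each of which descends to an \'etale neighborhood. Smooth base change and the K\"unneth formula are applied at each finite level before passing to the limit.

\begin{proposition}\label{prop:product}
The rank of $\cH$ is lower semicontinuous. Let $s\in V_h^\circ(\kk)$, and let $V_{(s)}$ be the henselization of $V_h$ at $s$. For each singular point $\sigma$ of $S_s$, there are a henselization $T_\sigma$ of an affine space at the origin, a local morphism $\varphi_\sigma:V_{(s)}\to T_\sigma$, a sheaf $\Phi_\sigma$ on $T_\sigma$, and an open set $T_\sigma^{\min}\subset T_\sigma$ with the following properties.
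\begin{enumerate}[\rm(a)]
\item The map $(\varphi_\sigma)_\sigma$ is the henselization of a smooth morphism to the product of the affine spaces.
\item The rank of $\Phi_\sigma$ is lower semicontinuous, and on $V_{(s)}$ there is an exact sequence
\begin{equation}\label{eq:vanishing-sequence}
 0\longrightarrow\cH_s\longrightarrow\cH\longrightarrow\bigoplus_\sigma\varphi_\sigma^*\Phi_\sigma\longrightarrow0,
\end{equation}
where $\cH_s$ is a constant sheaf and $\varphi_\sigma^*\Phi_\sigma$ is the sheaf of vanishing cycles at $\sigma$.
\item A point $v$ of $V_{(s)}$ is minimal if and only if $\varphi_\sigma(v)\in T_\sigma^{\min}$ for every $\sigma$.
\end{enumerate}
\end{proposition}

Since minimality is an open condition, the first assertion shows that $X_{h,d}$ is locally closed.

\begin{proof}
Near $\sigma$ the family is given by $F_v=x^3+Ax+B-y^2$. Choose polynomials $e_i$ that form a basis of the Tjurina algebra
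\[
 \mathcal T_\sigma=\cO_{\A^3,\sigma}/(F_s,\partial_xF_s,\partial_yF_s,\partial_tF_s).
\]
The deformation $F_s+\sum_iz_ie_i$ is formally versal. Thus $F_v$ is obtained from it by a formal substitution $z_i=z_i(v)$, a formal change of coordinates depending on $v$, and multiplication by a unit. The nested Artin approximation theorem \cite[Theorem~5.8]{Rond} allows us to take all these series algebraic, with the $z_i$ still depending only on $v$. This defines $\varphi_\sigma$, with $T_\sigma$ the henselization of the $z$-space. The henselization of $\mathcal S$ at $(s,\sigma)$ is then pulled back from the versal family.

Up to an automorphism of $\mathcal T_\sigma$, the differential of $\varphi_\sigma$ is $(\dot A,\dot B)\mapsto\dot Ax+\dot B\in\mathcal T_\sigma$. Let $t_0$ be the image of $\sigma$ in $\PP^1$. In $\mathcal T_\sigma$ we have $y=0$ and $3x^2=-A$, so $1$ and $x$ generate $\mathcal T_\sigma$ over $\cO_{\PP^1,t_0}$. We also have
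\[
 2Ax+3B=3F_s-x\,\partial_xF_s=0,\qquad A'x+B'=\partial_tF_s=0
\]
in $\mathcal T_\sigma$. Thus $\mathcal T_\sigma$ is a quotient of $\mathcal Q_{t_0}$, and Lemma~\ref{lem:surj} proves~(a).

For (b) we use vanishing cycles over a general base. Let $g:\mathcal Y\to T$ be a morphism of finite type to a noetherian strictly henselian scheme, whose non-smooth locus is quasi-finite over $T$. Let $g_{(\sigma)}$ be its henselization at a closed point $\sigma$ of the special fiber. Then the cone of $\Z/\ell^m\to Rg_{(\sigma)*}\Z/\ell^m$ is constructible, and its formation commutes with base change \cite[Proposition~6.1]{Orgogozo}, \cite[Proposition~2.8]{Saito}. Each stalk may therefore be computed over a trait, where it is the classical complex of vanishing cycles.

For a flat family of surfaces that are locally hypersurfaces with isolated singularities, this complex is concentrated in degree two. Indeed, its shift by two is perverse and has finite support; see \cite[2.10]{Illusie}. Let $\Phi_\sigma$ be the sheaf obtained in this way from the versal family. Since $H^3(S_s)=0$, the natural maps give a sequence on $V_{(s)}$ with stalks
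\[
 0\longrightarrow H^2(S_s)\longrightarrow H^2(S_v)\longrightarrow\bigoplus_\sigma(\varphi_\sigma^*\Phi_\sigma)_v\longrightarrow0.
\]
It is exact, because over a trait it is the usual sequence of vanishing cycles. The first map is an isomorphism on the two Leray pieces $\Q_\ell(-1)$, and~\eqref{eq:vanishing-sequence} follows.

The same argument on traits shows that every specialization map of $\cH$ is injective. By~\eqref{eq:vanishing-sequence} and the faithful flatness of $\varphi_\sigma$, this also holds for $\Phi_\sigma$. Both semicontinuity assertions follow.

Finally, a Weierstrass equation is minimal at a point if and only if the surface has at worst a rational double point above it \cite[\S2]{Miranda}. This property is \'etale local on the surface. Let $T_\sigma^{\min}$ be the locus where the henselized versal family has only such singularities. Every singular point of $S_v$ specializes to some $\sigma$, so (c) holds. The preimage of $T_\sigma^{\min}$ in $V_{(s)}$ is open, and so $T_\sigma^{\min}$ is open by faithful flatness.
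\end{proof}

\section{Vanishing in a linear range}\label{sec:vanishing}

In this section we prove the following result. Put $\kappa=10^{-6}$.

\begin{proposition}\label{prop:vanishing}
Let $h$ exceed a suitable absolute constant. For all $d,l\ge0$ and $k\ge h/20$,
\[
 H_c^i\bigl(X_{h,d},\ext^k\cH\otimes\Sym^l\cH\bigr)=0\qquad(i>2M-\kappa h).
\]
\end{proposition}

\subsection{A Lefschetz lemma}

\begin{lemma}\label{lem:lefschetz}
Let $\Gm$ act linearly on $V=\A^M$ with positive weights, and let $\cF$ be an equivariant sheaf on $V$. Let $W\subset V$ be a stable linear subspace, and let $Z\subset W$ be closed of codimension at least $g$. Suppose that $\RHom_{V_{(s)}}(\cF,\Q_\ell)$ is concentrated in degrees at least $g$ for every closed point $s\in W\setminus Z$. Then $H_c^i(V,\cF)=0$ for $i>2M-g$.
\end{lemma}

\begin{proof}
Put $\cK=R\mathcal Hom(\cF,\Q_\ell)$. By Verdier duality, we must show that $H^i(V,\cK)=0$ for $i<g$. Since $\cF[M]$ lies in ${}^pD^{\le0}$, its dual $\cK[M]$ lies in ${}^pD^{\ge0}$. Restriction to a hyperplane, followed by the shift $[-1]$, preserves ${}^pD^{\ge0}$ \cite[4.1.10]{BBD}. Thus $\cK|_W[\dim W]\in{}^pD^{\ge0}$, and consequently
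\[
 H^i_Z(W,\cK|_W)=0\qquad(i<\dim W-\dim Z).
\]
The hypothesis on stalks gives $H^i(W\setminus Z,\cK|_W)=0$ for $i<g$. Hence $H^i(W,\cK|_W)=0$ for $i<g$.

For a complex equivariant under a contracting linear action of $\Gm$, global cohomology equals the stalk at the origin; see \cite{Springer,Braden}. Applying this on $V$ and on $W$ gives $R\Gamma(V,\cK)\cong\cK_0\cong R\Gamma(W,\cK|_W)$.
\end{proof}

\subsection{Monodromy at a non-minimal point}
Let $e\ge3$. On the dense open subset of $V_e$ where $\Delta$ has $12e$ distinct zeros, $\cH$ is lisse of rank $12e-4$ and carries a nondegenerate symmetric pairing. We use the known fact that its geometric monodromy group is Zariski dense in the full orthogonal group. See Katz~\cite[Chapter~10]{KatzMMP}, or the stronger integral statement of de Jong--Friedman~\cite{dJF} and Landesman~\cite[Theorem~4.4]{Landesman}. We need the same fact with one fiber prescribed.

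\begin{lemma}\label{lem:fixedfiber}
Let $\alpha,\beta\in\kk$ satisfy $\alpha\beta(4\alpha^3+27\beta^2)\ne0$, and let $L=\{v\in V_e:v(0)=(\alpha,\beta)\}$. The generic member of $L$ has $12e$ distinct singular fibers, and the monodromy of $\cH$ at the generic point of $L$ is Zariski dense in $\mathrm O(12e-4)$.
\end{lemma}

\begin{proof}
Consider the map
\[
 Y=L\times\A^1\times\Gm\longrightarrow V_e,\qquad
 (A,B,t_0,c)\longmapsto\bigl(c^4A(t-t_0),\,c^6B(t-t_0)\bigr).
\]
The pullbacks of $\cH$ to $Y$ from $V_e$ and from $L$ are isomorphic. The fiber over the geometric generic point $(A,B)$ of $V_e$ consists of the pairs $(t_0,c)$ with $A(t_0)=c^4\alpha$ and $B(t_0)=c^6\beta$. Here $t_0$ is any root of $\beta^2A^3-\alpha^3B^2$, and each root gives two values of $c$. There are at least three distinct roots, as one sees by specializing to $B=0$. In particular, the map is dominant and generically finite. This proves the first assertion, and shows that the closure of the monodromy on $L$ contains $\mathrm{SO}(12e-4)$.

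Suppose that the closure is $\mathrm{SO}(12e-4)$. Then $\kk(Y)$ contains the quadratic extension of $\kk(V_e)$ defined by $\det\cH$. This divides the geometric generic fiber into two nonempty blocks, which are permuted by the Galois group of $\kk(V_e)$. That group is transitive on ordered pairs of points with different values of $t_0$. Indeed, such pairs form an irreducible variety, because the values of $(A,B)$ at two distinct points can be prescribed independently. Among three points with distinct $t_0$, two lie in the same block. So any two points with distinct $t_0$ lie in the same block, and there is only one block. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:local}
Let $s=(A,B)\in V_h^\circ(\kk)$, and suppose that
\[
 A=\alpha t^{4e}+O(t^{4e+1}),\qquad B=\beta t^{6e}+O(t^{6e+1}),\qquad
 \alpha\beta(4\alpha^3+27\beta^2)\ne0.
\]
Let $\sigma$ be the singular point of $S_s$ above $t=0$, and let $\Phi$ be the generic stalk of $\Phi_\sigma$. Then $\dim\Phi=12e-2$. For $k\ge4$ and $l\ge0$, the Galois representation $\ext^k\Phi\otimes\Sym^l\Phi$ has no nonzero trivial quotient.
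\end{lemma}

\begin{proof}
Let $K_0=\kk(\lambda_0,\dots,\lambda_{4h},\lambda_0',\dots,\lambda_{6h}')$ be a rational function field. Over $K_0[[\tau]]$, consider
\[
 A_\tau=A+\sum_{i=0}^{4h}\lambda_i\tau^{\max(4e-i,1)}t^i,\qquad
 B_\tau=B+\sum_{i=0}^{6h}\lambda_i'\tau^{\max(6e-i,1)}t^i.
\]
This defines a local morphism $\operatorname{Spec}K_0[[\tau]]\to V_{(s)}$ which sends the generic point to the generic point. It suffices to prove the lemma for the action of the Galois group of $K_0((\tau))$. By base change, $\Phi$ is the group of vanishing cycles at $\sigma$ of this one-parameter family of surfaces. Push forward along $f$. The constant sheaves $f_*\Q_\ell$ and $R^2f_*\Q_\ell$ have no vanishing cycles, and the stalk of $\cV$ at a cuspidal fiber is zero. Hence $\Phi$ is the stalk at $t=0$ of the nearby cycle sheaf $R^1\Psi(\cV)$.

Blow up the point $t=\tau=0$ of $\PP^1_{K_0[[\tau]]}$, and let $\Sigma$ be the exceptional line. By proper base change,
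\[
 \Phi=H^1\bigl(\Sigma_{\overline K_0},R\Psi(\cV)\bigr),
\]
where the nearby cycles are now taken on the blowup. In the chart $t=\tau t_1$, divide $(A_\tau,B_\tau)$ by $(\tau^{4e},\tau^{6e})$. In the chart $\tau=t\,t_2$, divide by $(t^{4e},t^{6e})$. This gives a new Weierstrass model near $\Sigma$, isomorphic to the old one where $\tau\ne0$. Its restriction to $\Sigma$, in the coordinate $t_2$, is
\[
 v_0=\Bigl(\alpha+\sum_{i<4e}\lambda_it_2^{4e-i},\ \beta+\sum_{i<6e}\lambda_i't_2^{6e-i}\Bigr).
\]
This is the generic member of the space $L$ of Lemma~\ref{lem:fixedfiber}.

The surface $S_{v_0}$ is smooth. So in the first chart the new model is smooth over $K_0[[\tau]]$ along the special fiber, and $R\Psi(\cV)=\cV_{v_0}$ there. The remaining point of $\Sigma$ is the node $t=t_2=0$ of the special fiber. Near it the new model is a smooth family of elliptic curves, with fiber $E_0:y^2=x^3+\alpha x+\beta$ at the node. The vanishing cycles of the curve $t\,t_2=\tau$ are $\Q_\ell(-1)$ in degree one. So the cone of $\cV_{v_0}\to R\Psi(\cV)|_\Sigma$ is $H^1(E_0)(-1)[-1]$, supported at the node. Since $H^2(\Sigma_{\overline K_0},\cV_{v_0})=0$, we obtain an exact sequence
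\begin{equation}\label{eq:bubble}
 0\longrightarrow H\longrightarrow\Phi\longrightarrow H^1(E_0)(-1)\longrightarrow0,
 \qquad H=H^1(\Sigma_{\overline K_0},\cV_{v_0}).
\end{equation}
Thus $\dim\Phi=12e-2$. The Galois group acts trivially on the quotient, as $E_0$ is defined over $\kk$. By Lemma~\ref{lem:fixedfiber}, its image in $\mathrm O(H)$ is Zariski dense.

By~\eqref{eq:bubble}, $\ext^k\Phi\otimes\Sym^l\Phi$ has a filtration whose graded pieces are sums of representations $\ext^{k'}H\otimes\Sym^{l'}H$ with $k'\ge k-2\ge2$. These are semisimple, so it remains to show that they have no $\mathrm O(H)$-invariants. We may extend scalars to $\overline{\Q}_\ell$. An invariant is an equivariant polynomial map $H\to\ext^{k'}H$. Complete a non-isotropic vector $y_1$ to an orthogonal basis $y_1,y_2,\dots$. The value of the map at $y_1$ is fixed by the reflection in each $y_i$ with $i\ge2$. Every basic wedge of degree $k'\ge2$ is negated by one of these reflections, so the value is zero. Non-isotropic vectors are dense, so the map is zero.
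\end{proof}

\subsection{Proof of Proposition~\ref{prop:vanishing}}
Let $\cF$ be the restriction of $\ext^k\cH\otimes\Sym^l\cH$ to $X_{h,d}$, extended by zero to $V_h$. It is equivariant for the action $(A,B)\mapsto(c^4A,c^6B)$ of $\Gm$, which lifts to $\mathcal S$. Put
\[
 e=840,\qquad \nu=\lfloor h/(e+1)\rfloor,\qquad h_1=h-e\nu,\qquad g=\lfloor\nu/e\rfloor.
\]
Then $\nu\le h_1\le\nu+e$. For large $h$ we have $\nu\ge12e$ and $g\ge\kappa h$. Choose a set $\Gamma\subset\kk$ of $\nu$ points, put $G=\prod_{\gamma\in\Gamma}(t-\gamma)$, and let
\[
 W=\{(G^{4e}A_1,\,G^{6e}B_1):(A_1,B_1)\in V_{h_1}\}\subset V_h.
\]
Call $\gamma\in\Gamma$ \emph{regular} for a point of $W$ if $A_1B_1(4A_1^3+27B_1^2)$ does not vanish at $\gamma$. Let $Z\subset W$ be the closed set where either $\Omega=0$ or at least $g$ points of $\Gamma$ are not regular. On $W$ we have $\Omega(A,B)=G^{10e}\Omega(A_1,B_1)$, so the first condition has codimension at least $4h_1$ by~\eqref{eq:insep}. The second has codimension $g$, because evaluation $V_{h_1}\to(\A^2)^\Gamma$ is surjective. By Lemma~\ref{lem:lefschetz}, it suffices to show that $\RHom_{V_{(s)}}(\cF,\Q_\ell)$ lies in degrees at least $g$ for each closed point $s\in W\setminus Z$.

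Apply Proposition~\ref{prop:product} at $s$. Let $T_{\sigma,i}\subset T_\sigma^{\min}$ be the locally closed set where $\Phi_\sigma$ has rank $i$. Then $X_{h,d}\cap V_{(s)}$ is the disjoint union of the sets
\[
 \bigcap_\sigma\varphi_\sigma^{-1}(T_{\sigma,i_\sigma}),\qquad
 \dim\cH_s+\sum_\sigma i_\sigma=12h-d-4.
\]
Each of these is open and closed in the union, by semicontinuity. Using~\eqref{eq:vanishing-sequence}, we obtain a finite filtration of $\cF$ on $V_{(s)}$ whose graded pieces have the form
\begin{equation}\label{eq:piece}
 \bigl(\ext^{k_0}\cH_s\otimes\Sym^{l_0}\cH_s\bigr)\otimes\bigotimes_\sigma\varphi_\sigma^*\cF_\sigma,
 \qquad k_0+\sum_\sigma k_\sigma=k.
\end{equation}
Here $\cF_\sigma$ is the restriction of $\ext^{k_\sigma}\Phi_\sigma\otimes\Sym^{l_\sigma}\Phi_\sigma$ to $T_{\sigma,i_\sigma}$, extended by zero. Duality commutes with external tensor products and, up to shift, with smooth pullback. So by Proposition~\ref{prop:product}(a), the functor $\RHom(-,\Q_\ell)$ sends~\eqref{eq:piece} to a direct sum of copies of
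\begin{equation}\label{eq:kunneth}
 \bigotimes_\sigma\RHom_{T_\sigma}(\cF_\sigma,\Q_\ell).
\end{equation}

Every factor in~\eqref{eq:kunneth} lies in nonnegative degrees. Call $\sigma$ regular if it lies above a regular point of $\Gamma$. If $\sigma$ is regular and $k_\sigma\ge4$, then its factor lies in positive degrees. Indeed, a morphism from $\cF_\sigma$ to a constant sheaf is determined by its generic stalk, and that is zero by Lemma~\ref{lem:local}.

It remains to count such $\sigma$ when~\eqref{eq:piece} is nonzero. Let $\mu_\sigma$ be the generic rank of $\Phi_\sigma$. Then $k_0\le\dim\cH_s$, and $k_\sigma\le\mu_\sigma$ by semicontinuity. By~\eqref{eq:rank} and~\eqref{eq:vanishing-sequence}, we have $\dim\cH_s+\sum_\sigma\mu_\sigma\le12h$. There are at least $\nu-g$ regular $\sigma$, and each has $\mu_\sigma=12e-2$. Thus
\[
 k_0+\sum_{\sigma\text{ not regular}}k_\sigma
 \le12h-(12e-2)(\nu-g)\le12h_1+2\nu+12eg\le27\nu.
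\]
The regular $\sigma$ with $k_\sigma\le3$ contribute at most $3\nu$ to $k$. Since $k\ge h/20\ge42\nu$, the other regular $\sigma$ contribute at least $12\nu$. Each contributes less than $12e$, so there are at least $\nu/e\ge g$ of them. Hence~\eqref{eq:kunneth} lies in degrees at least $g$, as required.\qed

\section{From cohomology to sums over curves}\label{sec:sums}

To apply the trace formula with $q$ fixed, we must bound the number of Frobenius eigenvalues that contribute. We do so by writing our sums in terms of equations of bounded degree in $O(h)$ variables. The use of auxiliary polynomials for this purpose follows Sawin--Shusterman~\cite{SSh} and Gou--Wang--Xu~\cite[\S7]{GWX}.

For $r\ge1$, put
\[
 S_{k,l}(r)=\sum_{v\in X_{h,d}(\F_{q^r})}c_k(v)\,m_l(v),
\]
where the $L$-function is taken over $\F_{q^r}(t)$.

\begin{lemma}\label{lem:complexity}
Let $h\ge1$ and $0\le k,l\le13h$. There are complex numbers $\alpha_i$ and signs $\pm$, at most $C^h$ in number and independent of $r$, such that $S_{k,l}(r)=\sum_i\pm\alpha_i^r$ for all $r\ge1$.
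\end{lemma}

\begin{proof}
Fix a nontrivial additive character $\psi$ of $\F_q$, and let $\psi_r$ be its composition with the trace from $\F_{q^r}$. Consider a function of several variables $v$ in $\F_{q^r}$, defined for every $r$. We say that it has \emph{size} at most $m$ if it is a sum of at most $2^m$ functions
\[
 \pm\gamma^r\sum_{y\in\F_{q^r}^m}\psi_r(F(v,y)).
\]
Here the sign, the number $\gamma\in\mathbb C$, and the polynomial $F$ over $\F_q$ are independent of $r$, and $\deg F\le10$. Sizes add under multiplication. Summing over $m$ variables, or adding $2^m$ functions, increases the size by at most $m$. The indicator of a polynomial equation of degree at most nine has size one, by orthogonality.

The compactly supported Betti numbers of the Artin--Schreier sheaf of a polynomial of degree at most $10$ on $\A^m$ have sum at most $C^m$ \cite[Theorem~12]{KatzBetti}. By the trace formula, it therefore suffices to show that $c_k$, $m_l$ and the indicator of $X_{h,d}$ have size $O(h)$ as functions of $(A,B)$.

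\emph{Step 1: Operations on polynomials.}
Let $S$ be monic of a prescribed degree. For polynomials of degree $O(m)$, each of the following operations costs size $O(m)$.
\begin{enumerate}[(i)]
\item Products, remainders modulo $S$, and divisibility by $S$ are described by $O(m)$ equations. The product, quotient and remainder are new variables that are uniquely determined.
\item A polynomial is prime to $S$ if and only if it has an inverse modulo $S$, and that inverse is unique. Applied to $S'$, this detects whether $S$ is squarefree.
\item Put $g_r=\sum_{y\in\F_{q^r}}\psi_r(y^2)$. The Hasse--Davenport relation says that $-g_r=(-g_1)^r$. For squarefree $S$ it gives
\[
 \mu(S)=(-g_r)^{-\deg S}\sum_{y\bmod S}\psi_r\bigl(\operatorname{Tr}y^2\bigr).
\]
Here $\operatorname{Tr}y^2$ is the trace from $\F_{q^r}[t]/(S)$ to $\F_{q^r}$. It is the coefficient of $t^{\deg S-1}$ in the remainder of $y^2S'$ modulo $S$.
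\item For squarefree $S$, the function $\chi_S=\prod_{P\mid S}\chi_P$ is the indicator of $(S,\Delta)=1$. With $|S|=q^{r\deg S}$, we also have
\[
 a_S:=\prod_{P\mid S}a_P=\sum_{S=S_1S_2}|S_1|\,\mu(S_2)\,
 \#\{(x,y)\bmod S_2:y^2\equiv x^3+Ax+B\}.
\]
Both functions depend only on the remainders of $A$ and $B$ modulo $S$.
\end{enumerate}

\emph{Step 2: The coefficients.}
First consider the product over finite places. The coefficient of $u^l$ in $\prod_P\cL_P(u)^{-1}$ is
\[
 q^{-rl}\sum_{\substack{ST\text{ squarefree}\\ \deg S+2\deg T=l}}\mu(S)\,a_S\,\chi_T\,|T|,
\]
which has size $O(h)$. For $\prod_P\cL_P(u)$, expand each factor~\eqref{eq:LP} as a sum over words in its two nonconstant terms. Let $S_i$ and $T_i$ be the products of the primes whose word has, in position $i$, the linear term and the quadratic term respectively. The coefficient of $u^k$ is then
\[
 q^{-rk}\sum_{(S_i,T_i)_{i\ge1}}\ \prod_i a_{S_i}\,\mu(T_i)\,\chi_{T_i}\,|T_i|.
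\]
The sum is over sequences with $S_iT_i$ squarefree, $S_{i+1}T_{i+1}\mid S_iT_i$, and $\sum_i(\deg S_i+2\deg T_i)=k$. There are $2^{O(k)}$ choices for the sequence of degrees. Fix one of them. Reduce $(A,B)$ modulo $S_1T_1$, reduce the remainders modulo $S_2T_2$, and so on. The first stage costs $O(h)$. For $i\ge2$, stage $i$ together with its conditions and weights costs $O(\deg S_{i-1}T_{i-1})$. The total size is $O(h)$.

The factor at infinity is given by the same formulas for the polynomials $t^{4h}A(1/t)$ and $t^{6h}B(1/t)$, with every modulus restricted to $\{1,t\}$. Convolving the two sets of coefficients shows that $c_k$ and $m_l$ have size $O(h)$.

\emph{Step 3: The stratum.}
The function $1-\ind_{\Omega=0}$ has size $O(h)$. On $V_h^\circ$, minimality at the finite places is detected by $\sum_{S^4\mid A,\,S^6\mid B}\mu(S)$. For a minimal pair, the finite part of the conductor has degree $\deg\operatorname{rad}\Delta+\deg\operatorname{rad}\gcd(A,B)$. For any nonzero polynomial $F$,
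\[
 \ind_{\deg\operatorname{rad}F=i}=\sum_{\substack{ST\mid F,\ ST\text{ squarefree}\\ \deg S=i}}\mu(T).
\]
We apply this with the condition $ST\mid\Delta$, and with the conditions $ST\mid A$ and $ST\mid B$. All degrees are at most $12h$. Minimality and the conductor exponent at infinity are determined by the vanishing of boundedly many polynomials of degree at most three. So the indicator of $X_{h,d}$ has size $O(h)$.
\end{proof}

\begin{proposition}\label{prop:long}
For all $h\ge1$ and $d\ge0$, we have
\begin{equation}\label{eq:count}
 \#X_{h,d}(\F_q)\le C^hq^{M-d}.
\end{equation}
If $h$ is sufficiently large, $h/20\le k\le12h$, and $l\le13h$, then
\begin{equation}\label{eq:long}
 \Bigl|\sum_{v\in X_{h,d}(\F_q)}c_k(v)\,m_l(v)\Bigr|\le C^hq^{M-\kappa h/2}.
\end{equation}
\end{proposition}

\begin{proof}
In Lemma~\ref{lem:complexity}, cancel equal terms of opposite sign. Each remaining nonzero $\alpha_i$ then gives a pole of $\sum_rS_{k,l}(r)y^r$ at $y=1/\alpha_i$. So if $|S_{k,l}(r)|/Q^r$ is bounded in $r$ for some $Q>0$, every remaining $\alpha_i$ has modulus at most $Q$, and $|S_{k,l}(1)|\le C^hQ$.

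For $k=l=0$ we may take $Q=q^{M-d}$, by Lemma~\ref{lem:dim}. In general, $(-1)^kc_km_l$ is the trace function of $\ext^k(\cH(1))\otimes\Sym^l(\cH(1))$, which is pointwise pure of weight zero on $X_{h,d}$. By Deligne's theorem~\cite{Deligne}, the Frobenius eigenvalues on its $H_c^i$ have modulus at most $q^{i/2}$. For $k\ge h/20$, Proposition~\ref{prop:vanishing} and the trace formula therefore allow $Q=q^{M-\kappa h/2}$.
\end{proof}

\section{Murmurations from ratios}\label{sec:main}

Put $\eta=\kappa/4$. We choose $q_0$ so large that each of the absolute constants $C$ below satisfies $C\le q_0^{\eta/12}$, and we assume $q>q_0$.

\subsection{Short coefficients and the Euler product}

\begin{proposition}\label{prop:short}
For $0\le k,l,d\le h/10$, we have
\[
 \sum_{v\in X_{h,d}(\F_q)}c_k(v)\,m_l(v)=q^MR_{k,l,d}+O(q^{M-h/4}).
\]
\end{proposition}

\begin{proof}
Define $c_k$ and $m_l$ on all of $\prod_P\cO_P^2$ as the coefficients of $\prod_P\cL_P(u)^{\pm1}$, whether or not the pairs are minimal. There are at most $2q^i$ effective divisors of degree $i$. So the Hasse bound gives $|c_k|,|m_k|\le4(k+1)q^{k/2}$, and
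\begin{equation}\label{eq:trivial}
 c_km_l\ll h^2q^{h/10}.
\end{equation}
For a squarefree effective divisor $Q$, put $f_Q=c_km_l\,[z^d]\prod_{P\mid Q}\theta_P$, with $\theta_P$ as in~\eqref{eq:theta}. Then $|f_Q|\le2^{\deg Q}|c_km_l|$, and $f_Q$ is supported on a set of measure at most $q^{-2\deg Q}$. Expanding $\prod_P(1+\theta_P)$ gives
\begin{equation}\label{eq:sieve}
 \sum_{v\in X_{h,d}(\F_q)}c_km_l=\sum_{v\in V_h^\circ(\F_q)}\sum_Qf_Q(v),\qquad
 R_{k,l,d}=\sum_Q\int f_Q.
\end{equation}
The second series converges absolutely. Its terms with $\deg Q>h/2$ contribute $O(h^2q^{h/10}(2/q)^{h/2})$.

Suppose that $\deg Q\le h/2$. Then $f_Q$ is a sum of functions, each of which is periodic modulo a divisor of degree at most $k+l+d+6\deg Q\le4h$. The space $V_h(\F_q)$ surjects onto the pairs of residues modulo any such divisor. Hence
\[
 \sum_{v\in V_h(\F_q)}f_Q(v)=q^M\int f_Q.
\]
By~\eqref{eq:insep} and~\eqref{eq:trivial}, replacing $V_h$ by $V_h^\circ$ here costs $O(C^hq^{7h})$ in total over these $Q$.

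It remains to treat $\deg Q>h/2$ in the first identity of~\eqref{eq:sieve}. Write $v\in V_h^\circ(\F_q)$ as $(G^4A_1,G^6B_1)$, where $G$ defines an effective divisor of degree $i$ and $(A_1,B_1)\in X_{h-i,d_1}(\F_q)$. The places with $\theta_P(v)\ne0$ have total degree at most $i+d_1\le12h$. So only $v$ with $i+d_1>h/2$ contribute, and each has $\sum_Q|f_Q(v)|\le C^h|c_km_l|$. By~\eqref{eq:count}, the number of such $v$ is at most
\[
 \sum_{i+d_1>h/2}2q^i\,C^hq^{M-10i-d_1}\ll h^2C^hq^{M-h/2}.
\]
The total error is therefore $O(C^hq^{M-2h/5})=O(q^{M-h/4})$.
\end{proof}

\subsection{Curves of prescribed height and conductor degree}

\begin{proposition}\label{prop:stratum}
Let $h$ be sufficiently large, $d\ge0$, $n=12h-d$ and $|j|\le h/30$. Then
\begin{align}
 \sum_{v\in X_{h,d}(\F_q)}\epsilon(E_v)\,\overline a_{n+j}(E_v)
   &=q^M[z^d]\,\cG_j(z)+O(hq^{M-5d/6-\eta h/12}),\label{eq:stratum}\\
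 \#X_{h,d}(\F_q)&=q^M[z^d]\,\cD(z)+O(hq^{M-5d/6-\eta h/12}),\label{eq:stratumcount}
\end{align}
where $E_v$ is the elliptic curve defined by $v$.
\end{proposition}

\begin{proof}
Suppose first that $d>\eta h$. Then $C^h\le q^{d/12}$. By~\eqref{eq:count} and Lemma~\ref{lem:explicit}, both left sides are $O(hq^{M-11d/12})$. By~\eqref{eq:coeff}, so are both main terms. This is within the stated error.

Now let $d\le\eta h$. It suffices to obtain the error $O(q^{M-\eta h})$. For~\eqref{eq:stratumcount}, take $k=l=0$ in Proposition~\ref{prop:short}. For~\eqref{eq:stratum}, sum~\eqref{eq:explicit} over $X_{h,d}(\F_q)$. We have $|j+4|\le h/20$ and $n+j\ge11h$, so the error in~\eqref{eq:explicit} is negligible.

The term $c_N=c_Nm_0$ and the terms with $k\ge h/20$ are covered by~\eqref{eq:long}. Together they contribute $O(h^2C^hq^{M-2\eta h})$. For $k<h/20$ we have $k+j+4\le h/10$, so Proposition~\ref{prop:short} applies. These terms contribute
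\[
 -q^M\sum_{k<h/20}kR_{k,k+j+4,d}+O(h^2q^{M-h/4}).
\]
By~\eqref{eq:coeff}, extending the sum to all $k$ costs $O(hq^{M-h/100})$, and the result is $q^M[z^d]\cG_j(z)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:conductor} and~\ref{thm:height}}
For Theorem~\ref{thm:conductor}, fix $n$ and sum Proposition~\ref{prop:stratum} over $h\ge n/12$, with $d=12h-n$. Only finitely many of the strata are nonempty, by Lemma~\ref{lem:dim}. Each class in $\mathcal E(n)$ is counted $(q-1)/2$ times. Since $M=5(n+d)/6+2$, the errors add up to
\[
 \ll q^{5n/6}\sum_{h\ge n/12}hq^{-\eta h/12}\ll nq^{5n/6-\eta n/144}.
\]
For $F=\cG_j$ or $F=\cD$, the main terms add up to
\begin{equation}\label{eq:roots}
 q^{5n/6+2}\sum_{d\equiv-n\,(12)}q^{5d/6}[z^d]F(z)
 =\frac{q^{5n/6+2}}{12}\sum_{\xi^{12}=1}\xi^nF(\xi q^{5/6}).
\end{equation}
The series converges because $5/6<11/12$. Every Taylor coefficient of $\cD$ is positive, as one sees from type $\mathrm I_{d+1}$ at a place of degree one. So for $F=\cD$ the quantity~\eqref{eq:roots} is $q^{5n/6}$ times one of twelve positive constants. Dividing the two estimates proves Theorem~\ref{thm:conductor}, for any $c<\eta/144$.

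For Theorem~\ref{thm:height}, fix $h$ and sum Proposition~\ref{prop:stratum} over $d\ge0$. The main terms are $q^M\cG_j(1)$ and $q^M\cD(1)$, where $\cD(1)=(1-q^{-9})(1-q^{-10})$. The errors are $O(hq^{M-\eta h/12})$. This accounts for all curves of height $h$ whose $j$-invariant is not in $K^p$. By~\eqref{eq:insep} there are $O(q^{6h})$ other curves, and each contributes $O(h)$ by Lemma~\ref{lem:explicit}. Dividing proves Theorem~\ref{thm:height}.\qed

\end{document}
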